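# Liftings of elliptic surfaces with multiple fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every elliptic surface in characteristic $p\ge5$ has a formal lifting to characteristic zero, whatever its singular and wild fibres are. The non-liftable elliptic surfaces found by Partsch in characteristics two and three therefore have no analogue in any other characteristic. More precisely, every lifting of the Jacobian comes from a lifting of the surface. We obtain projective liftings for all elliptic surfaces over $\mathbb P^1$ in every characteristic, and for large classes of surfaces over other curves.

## 1. Introduction

Katsura and Ueno [KU] raised the question whether elliptic surfaces of Kodaira dimension one always lift from characteristic $p$ to characteristic zero. Partsch [Pa] showed that they do not for $p=2$ and $p=3$, by constructing elliptic fibre bundles without a formal lifting. His obstruction comes from the non-abelian automorphism groups of supersingular elliptic curves, and it gives nothing for larger $p$. In this article we settle the question of formal liftability in all remaining characteristics.

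**Theorem (6.4).** *If $p\ge5$, every elliptic surface has a formal lifting over a finite extension of the Witt vectors. Hence elliptic surfaces without a formal lifting to characteristic zero exist if and only if $p\le3$.*

For fibre bundles, Partsch also proved that every deformation of the Jacobian is induced by a deformation of the bundle. We extend this to liftings of arbitrary elliptic fibrations, at the cost of a finite extension of the base ring.

**Theorem (6.3).** *Let $p\ge5$ and let $X\to B$ be a relatively minimal elliptic surface. After a finite extension of the base ring, every lifting of the Weierstrass model of its Jacobian comes from a formal lifting of $X\to B$.*

The difficulty lies in the wild fibres. It is shown in [Pa, §5] that lifting certain isotrivial surfaces with wild fibres is equivalent to Oort's conjecture on cyclic actions on curves. That conjecture has since been proved by Obus–Wewers [OW] and Pop [Po], which settles those particular surfaces. We do not use their theorem.

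Next, we ask for projective liftings. Let $g$ be the genus of $B$.

**Theorem (7.2, 7.3).** *An elliptic surface $X\to B$ has a projective lifting in each of the following cases:*

1. *$B=\mathbb P^1$, with $p$ arbitrary;*
2. *$p\ge3$ and $\chi(\mathcal O_X)\ge2g-1$;*
3. *$p\ge5$, $\chi(\mathcal O_X)>0$, and either the formal Brauer group of the Jacobian has finite height or there is a multisection of degree prime to $p$.*

We do not know whether a projective lifting exists for every elliptic surface when $p\ge5$.

Our strategy is the one Deligne used for K3 surfaces [De]: the deformation space is too large to lie in characteristic $p$. The usual lower bound for its dimension does not see the multiple fibres, so it has to be improved. To each multiple fibre we attach an integer $N_b$, which equals one for a tame fibre, using Raynaud's Herbrand function as developed by Bertapelle and Tong [BT]. The main new step, in Section 4, is that a thickening of the fibre carrying $N_b$ independent functions deforms with the surface, together with all those functions. This removes $N_b$ obstructions to deforming the fibration. In Section 5 we use [BT] to show that the same fibre contributes at most $N_b$ moduli in characteristic $p$. Sections 6 and 7 compare the two bounds.

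## 2. Preliminaries

**Notation.** The field $k$ is algebraically closed of characteristic $p>0$, and $W$ is its ring of Witt vectors. By $V$ we denote a complete discrete valuation ring finite over $W$. Complete local rings are Noetherian and, unless stated otherwise, have residue field $k$. For such a ring $A$ we put $A_j=A/\mathfrak m_A^{j+1}$ and $A\{t\}=\varprojlim A_j((t))$. We use hulls and obstruction theories as in [Sch].

An *elliptic surface* is a morphism $f\colon X\to B$ from a smooth projective surface to a smooth projective curve, whose generic fibre is a smooth geometrically connected curve of genus one. A *formal deformation* over $A$ is a compatible system of flat deformations of $f$ over the rings $A_j$. Over $V$ we call it a *formal lifting*. Points lift to sections, which can be blown up, so **we assume that $X$ is relatively minimal**.

Let $g$ be the genus of $B$ and $d=\chi(\mathcal O_X)$. Let $J\to B$ be the identity component of the Néron model of the Jacobian, and $L=\operatorname{Lie}(J)^{-1}$. Fix a finite non-empty set $\Sigma\subset B$ such that $f$ is smooth over $U=B\setminus\Sigma$. The letter $t$ denotes a local parameter on $B$.

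**(2.1) Fibres.** Write a fibre as $mF$, where $m$ is the greatest common divisor of its multiplicities. Then $H^0(\mathcal O_F)=k$. If a line bundle on $F$ has degree zero on all components, its non-zero sections vanish nowhere [Mu]. A vertical divisor of self-intersection zero is a sum of multiples of such curves $F$.

We use two theorems of Liu, Lorenzini and Raynaud [LLR, Theorems 6.6 and 3.1]. First, $m$ is the order of the local torsor, and $F$ has the Kodaira type of the corresponding fibre of the Jacobian. Second, for any regular model over a discrete valuation ring with algebraically closed residue field, the kernel and cokernel of $R^1f_*\mathcal O\to\operatorname{Lie}(J)$ have the same length. In particular $\det Rf_*\mathcal O_X=L$ and $\deg L=d$.

**(2.2) Gluing.** A formal deformation $\mathcal X$ over $A$ has a piece $\mathcal X_U$ over $U$, and a piece $\mathcal X_b$ over the formal disc at each $b\in\Sigma$. Line bundles lift to these pieces, since the second coherent cohomology vanishes. So $\mathcal X_b$ is a projective scheme over $A[[t]]$.

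Conversely, such pieces glue along isomorphisms over the rings $A\{t\}$, and so do line bundles on them. This follows from [BL], applied over each $A_j$ to the affine open subsets of $X$.

**(2.3) Torsors.** The kernel of
$$H^1(k(B),J)\longrightarrow\bigoplus_{b\in B}H^1(k((t)),J)$$
is the Tate–Shafarevich group $\operatorname{Sha}(J)$. It equals the Brauer group of the minimal regular model $\bar J$ [Gr, §4]. If $d>0$, the map is surjective [CD, Corollary 5.4.6].

**(2.4) The formal Brauer group.** Suppose $d>0$, and let $\hat J$ be the sheaf of sections of $J$ that reduce to zero modulo $\mathfrak m_A$. As $H^0(L^{-1})=0$, the functor $\Phi=H^1(B,\hat J)$ is a smooth formal group of dimension $h^1(L^{-1})=d+g-1$. It is the formal Brauer group of $\bar J$ [AM]. Explicitly,
$$\Phi(A)=\prod_{b\in\Sigma}\hat J(A\{t\})\Big/\Big(\hat J(U_A)\oplus\prod_{b\in\Sigma}\hat J(A[[t]])\Big),$$
where $U_A$ is the formal scheme over $A$. The construction applies to any Weierstrass equation with $\deg L>0$, even one with zero discriminant, and it works in families.

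For large $e$, the image of $p^e$ on $\Phi$ is a smooth $p$-divisible subgroup independent of $e$. We denote its codimension by $u=u(J)$. Thus $u=\dim\Phi[p^e]$ for large $e$. Consequently $u$ is upper semicontinuous in families, and it vanishes exactly when $\Phi$ has finite height.

*If $\kappa\supset k$ is algebraically closed, each element of $\operatorname{Sha}(J_\kappa)$ is defined over a subfield of transcendence degree at most $u$ over $k$.* Indeed, the flat cohomology of $\mu_n$ on $\bar J$ in degree two is represented by a group scheme of finite type [BO, Corollary 1.6], whose $\kappa$-points surject onto $\operatorname{Br}(\bar J_\kappa)[n]$. The Kummer sequence maps its formal completion to $\Phi[n]$ with finite kernel, so its dimension is at most $u$. Compare [LLSTT, §3.1].

If $d=g=0$, then $J$ is constant and $\operatorname{Sha}(J)=0$, and we put $u=0$.

## 3. Liftings of the Jacobian

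In this section $p\ge5$. The minimal Weierstrass model of $J$ is given by the *Weierstrass datum* $(L,a_4,a_6)$, where $a_i\in H^0(B,L^i)$.

**(3.1) Proposition.** *The curve $B$ and the datum $(L,a_4,a_6)$ lift to $W$.*

*Proof.* If $a_4=0$, lift $B$ and the divisor of $a_6$. The line bundle of the lifted divisor has a sixth root lifting $L$, because $6$ is invertible. The case $a_6=0$ is similar.

Otherwise let $D_4,D_6$ be the divisors of $a_4,a_6$, and let $S$ be their joint support. A lifting $(\mathcal B,\mathcal S)$ of the marked curve determines liftings $\mathcal D_4,\mathcal D_6$ with the same multiplicities. We claim that it can be chosen with $3\mathcal D_4\sim2\mathcal D_6$.

This is automatic if $a_4^3/a_6^2$ is constant. If not, write $a_4^3/a_6^2=\psi^{p^e}$ with $d\psi\ne0$. It suffices to lift $\psi$ to a function whose divisor is supported on $\mathcal S$ with the same multiplicities. At each infinitesimal step the obstruction lies in $H^1(\mathcal O_B)$. Changing the lifting of $(B,S)$ changes the obstruction through the map
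$$d\log\psi\colon H^1(\Theta_B(-S))\to H^1(\mathcal O_B).$$
This map is surjective, since it comes from a non-zero map of line bundles on a curve. The claim follows.

Let $\mathcal L$ be a square root of $\mathcal O(\mathcal D_6-\mathcal D_4)$ lifting $L$. Then $\mathcal L^4\simeq\mathcal O(\mathcal D_4)$ and $\mathcal L^6\simeq\mathcal O(\mathcal D_6)$. After scaling by units of $W$, the corresponding sections lift $a_4$ and $a_6$. ∎

Now let $\mathcal X\to\mathcal B$ be a formal deformation of $f$ over $A$, and put $\lambda=\det Rf_*\mathcal O_{\mathcal X}$. Over $U$ this is the Hodge bundle of the relative Jacobian. So the Weierstrass coefficients of that Jacobian are sections of $\lambda^4$ and $\lambda^6$ over $U$.

**(3.2) Proposition.** *If $A$ is a domain, these sections extend to $\mathcal B$. They define a deformation of $(L,a_4,a_6)$, which we call the datum of $\mathcal X$.*

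*Proof.* Let $b\in\Sigma$. By Weierstrass preparation, $\mathcal X_b\to\operatorname{Spec}A[[t]]$ is smooth outside the zeros of a distinguished polynomial $\delta$. Each coefficient therefore has the form $c/\delta^e$ with $c\in A[[t]]$, and we must show that $c$ vanishes in $A[t]/(\delta^e)$.

This ring is free over $A$. So it suffices to show that the coefficient is regular in $K[[t-t_0]]$, where $K$ is an algebraic closure of the fraction field of $A$ and $t_0$ is a root of $\delta$.

The sheaf of continuous differentials of $\mathcal X_b$ over $A$ is locally free of rank two, since this holds along the closed fibre. Hence the base change of $\mathcal X_b$ to $K[[t-t_0]]$ is regular. By (2.1), $\lambda$ becomes the Hodge bundle of the Néron model there, and the coefficients are regular. The same comparison over $k$ identifies the reduction with $(L,a_4,a_6)$. ∎

## 4. Deformations of multiple fibres

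Here $p$ is arbitrary. Let $mF$ be the fibre over $b\in B$. Starting from $n_0=0$ and $\mu_0=1$, define
$$n_{i+1}=n_i+\mu_i,\qquad \mu_i=\text{the order of }\mathcal O(F)|_{n_iF}\quad(i\ge1).$$
Put $Y_i=n_iF$ and $\Gamma_i=\mu_iF$.

The $\mu_i$ divide $m$ and are eventually equal to $m$, since $\mathcal O(F)$ has order $m$ on the formal completion of $X$ along $F$. Let $N_b$ be the least $i$ with $\mu_i=m$, and set
$$Y=Y_{N_b},\qquad N=N(X)=\sum_bN_b.$$
Thus $N_b=0$ exactly when $m=1$. The function $i\mapsto n_i$ is the Herbrand function $\psi$ of [BT]. We include a proof of the properties we need.

**(4.1) Lemma.**

1. $H^0(\mathcal O_{Y_{i+1}})=k\oplus H^0(\mathcal O_{Y_i}(-\Gamma_i))$.
2. $h^0(\mathcal O_{nF})=h^1(\mathcal O_{nF})=i$ *for* $n_i\le n<n_{i+1}$.
3. *The order of $\mathcal O(F)|_{nF}$ is $m$ for $nF=Y$, and is smaller than $m$ for $nF\subsetneq Y$.*
4. *If $m>1$ and $h^0(\mathcal O_Y(\mu F))\ge N_b$, then $m$ divides $\mu$.*

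*Proof.* Let $n\ge0$ be $n_i$ or $n_i-1$, and consider a function on $nF+\Gamma_i$ which vanishes to exact order $j>0$ along $F$. By (2.1) it trivializes $\mathcal O(-jF)$ on $(n+\mu_i-j)F$. If $j<\mu_i$, this divisor contains $Y_i$, contrary to the definition of $\mu_i$. Hence
$$H^0(\mathcal O_{nF+\Gamma_i})=k\oplus H^0(\mathcal O_{nF}(-\Gamma_i)).$$
This proves (1). By induction it also gives $h^0(\mathcal O_{nF})=i$ for $n=n_i$ and for $n=n_{i+1}-1$. Since $h^0=h^1$, and $h^1$ is non-decreasing in $n$, we get (2).

For $n_i\le n<n_{i+1}$, the kernel of $\operatorname{Pic}(nF)\to\operatorname{Pic}(Y_i)$ is connected, and it has dimension zero by (2). This gives (3).

For (4), let $j$ be the least vanishing order along $F$ of a non-zero section of $\mathcal O_Y(\mu F)$. That section trivializes $\mathcal O((\mu-j)F)$ on $Y-jF$, so $h^0(\mathcal O_Y(\mu F))=h^0(\mathcal O_{Y-jF})$. Now (2) forces $j=0$, and (3) applies. ∎

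Let $X^\circ$ be the preimage of an affine neighbourhood of $b$. We call a deformation $\mathcal Y$ of $Y_i$ *cohomologically flat* if all functions on $Y_i$ lift to $\mathcal Y$ over every Artinian base. Then $H^0(\mathcal O_{\mathcal Y})$ is free of rank $i$ and commutes with base change.

In the next proposition the fibration is not assumed to deform.

**(4.2) Proposition.** *Let $\mathcal X^\circ$ be a formal deformation of the scheme $X^\circ$ over a complete local ring $\Lambda$. After a finite flat local extension of $\Lambda$, the divisor $Y$ extends to a cohomologically flat relative divisor on $\mathcal X^\circ$.*

*Proof.* We extend the $Y_i$ inductively, starting from the empty divisor. Suppose that $\mathcal Y$ is a cohomologically flat extension of $Y_i$, with $i<N_b$. Write $\Gamma=\Gamma_i$, and let $s$ be the canonical section of $\mathcal O(\Gamma)$.

Consider the functor of relative divisors $\mathcal G$ deforming $\Gamma$ for which $\mathcal O(\mathcal G)|_{\mathcal Y}$ is trivial. By cohomological flatness, deformations of the trivial line bundle on $\mathcal Y$ are pro-representable. So our functor is a closed subfunctor of the local Hilbert functor, and it is pro-represented by a $\Lambda$-algebra $Q$. We show that $Q$ is finite and flat.

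Since $\mu_i<m$, an effective divisor on $X$ algebraically equivalent to $\Gamma$ is vertical, has self-intersection zero, and has smaller degree than a fibre. There are only finitely many such divisors. Hence $Q/\mathfrak m_\Lambda Q$ is Artinian.

Put
$$P_0=\ker\big(H^1(X^\circ,\mathcal O)\to H^1(\mathcal O_{Y_i})\big),\qquad P_1=\ker\big(H^1(X^\circ,\mathcal O(\Gamma))\to H^1(\mathcal O_{Y_i}(\Gamma))\big).$$
Both restriction maps are surjective. Their targets have the same dimension, since $\mathcal O_{Y_i}(\Gamma)$ is trivial.

We have $H^0(X^\circ,\mathcal O)=H^0(X^\circ,\mathcal O(\Gamma))$. So multiplication by $s$ on $H^1$ has kernel $H^0(\mathcal O_\Gamma(\Gamma))$ and cokernel $H^1(\mathcal O_\Gamma(\Gamma))$, and these have equal dimension. It follows that the kernel and cokernel of $s\colon P_0\to P_1$ have the same finite dimension $e$. The kernel is the tangent space of our functor.

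The cokernel is an obstruction space. To see this, let $C\to C_0$ be a small extension with kernel $I$, and let $\mathcal G_0$ be a point of the functor over $C_0$. Lift $\mathcal O(\mathcal G_0)$ to a line bundle which is trivial on $\mathcal Y_C$. Such lifts exist and form a torsor under $P_0\otimes I$.

The obstruction to lifting the canonical section lies in $H^1(X^\circ,\mathcal O(\Gamma))\otimes I$. Its restriction to $Y_i$ vanishes, because every function on $\mathcal Y_{C_0}$ lifts to $\mathcal Y_C$. So it lies in $P_1\otimes I$, and changing the line bundle changes it by an arbitrary element of $sP_0\otimes I$.

Therefore $Q=\Lambda[[x_1,\dots,x_e]]/(r_1,\dots,r_e)$. As its closed fibre is Artinian, the $r_j$ form a regular sequence modulo $\mathfrak m_\Lambda$, and $Q$ is finite and flat over $\Lambda$.

Over $Q$ take the universal divisor $\mathcal G$. The ideal of $\mathcal G$ in $\mathcal Y+\mathcal G$ is $\mathcal O_{\mathcal Y}(-\mathcal G)\simeq\mathcal O_{\mathcal Y}$. Hence both summands in (4.1)(1) lift, and $\mathcal Y+\mathcal G$ is a cohomologically flat extension of $Y_{i+1}$. ∎

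Fix a lifting $\mathcal B$ of $B$ over $V$. Let $R$ be the hull of the functor of deformations of $X$ together with a map to $\mathcal B$ extending $f$. Let $h$ be the dimension of the space of vector fields on $X$ killed by $df$.

**(4.3) Theorem.** $\dim R\ge1+h+11d+N$.

*Proof.* The deformations are governed by the complex $\mathcal T=[\Theta_X\to f^*\Theta_B]$ in degrees $0$ and $1$. Write $T^i=\mathbb H^i(X,\mathcal T)$. Then $\dim T^0=h$, the tangent space is $T^1$, and obstructions lie in $T^2$. Moreover $T^3=0$, since the cokernel of $df$ is supported in dimension at most one.

Riemann–Roch gives $\chi(\Theta_X)=-10d$ and $\chi(f^*\Theta_B)=d$. Hence
$$\dim T^1-\dim T^2=h+11d.$$
It suffices to find a surjection $T^2\to k^N$ which kills all obstructions.

The sheaf $R^2f_*\mathcal T$ has finite support, and $T^2$ surjects onto its global sections because $B$ is a curve. Take an affine neighbourhood of $b$ on which $t$ is an étale coordinate and over which no other fibre is non-smooth. The stalk at $b$ is then
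$$\operatorname{coker}\big(dt\colon H^1(X^\circ,\Theta)\to H^1(X^\circ,\mathcal O)\big).$$

The image of an obstruction in this cokernel is computed as follows. Let $\Lambda\to\Lambda_0$ be a small extension with kernel $I$, and consider a deformation of $f$ over $\Lambda_0$. Its part over our neighbourhood lifts as a scheme to some $\mathcal X^\circ$ over $\Lambda$, since $H^2(X^\circ,\Theta)=0$. Take the obstruction $o\in H^1(X^\circ,\mathcal O)\otimes I$ to lifting the function $t$.

Apply (4.2) to $\mathcal X^\circ$, obtaining $\mathcal Y$ over a finite flat extension $\Lambda'$. The restriction of $t$ to $\mathcal Y\otimes\Lambda'/I\Lambda'$ lifts to $\mathcal Y$, by cohomological flatness. So the obstruction to this lifting is zero in $H^1(I\mathcal O_{\mathcal Y})$. Its image under $I\mathcal O_{\mathcal Y}=I\otimes_\Lambda\mathcal O_{\mathcal Y}\to I\otimes_k\mathcal O_Y$ is $o|_Y$. Thus $o|_Y=0$.

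For $\Lambda=k[\epsilon]$, this says that the image of $dt$ dies in $H^1(\mathcal O_Y)$. Restriction therefore defines a surjection from the stalk onto $H^1(\mathcal O_Y)\simeq k^{N_b}$, and it kills all obstructions. Summing over $b$ finishes the proof. ∎

We also need to know that $N$ does not increase under generization.

**(4.4) Proposition.** *Let $\mathcal X\to B\times\operatorname{Spec}A$ be a projective deformation of $f$ over a complete local $k$-domain. Its geometric generic fibre $X'$ is a relatively minimal elliptic surface with $\chi(\mathcal O_{X'})=d$ and $N(X')\le N(X)$.*

*Proof.* Vertical curves specialize to vertical curves, so the canonical class has degree zero on them. This gives minimality. The Euler characteristic is constant in the family.

For the inequality we may extend $k$ and replace $A$ by a complete discrete valuation ring dominating it. After a finite extension, the multiple fibres of $X'$ are defined over the fraction field, and the divisors $\mathcal Y$ of (4.2) exist.

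Let $m_xF_x$ be a multiple fibre of $X'$ such that $x$ specializes to $b$. The closure of $F_x$ has special fibre $(m/m_x)F$. In particular $m>1$. The generic fibre $Y'$ of $\mathcal Y$ is vertical of self-intersection zero, and $h^0(\mathcal O_{Y'})=N_b$. Let $y_xF_x$ be its part over $x$.

Suppose $h^0(\mathcal O_{y_xF_x})<N_x$. By (4.1)(2) and (3), the bundle $\mathcal O(\mu F_x)$ is trivial on $Y'$ for some $0<\mu<m_x$. Semicontinuity gives
$$h^0\big(\mathcal O_Y((\mu m/m_x)F)\big)\ge N_b,$$
contrary to (4.1)(4). Hence the sum of the $N_x$ over all $x$ specializing to $b$ is at most $h^0(\mathcal O_{Y'})=N_b$. ∎

## 5. Families of torsors in characteristic $p$

In this section $p$ is arbitrary, and **we assume $d>0$ or $g=0$**. Let $\kappa\supset k$ be algebraically closed. For a Jacobian $J'$ over $B_\kappa$, let $\tau(J')$ be the least transcendence degree over $k$ of a field of definition.

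**(5.1) Proposition.** *Let $X'\to B_\kappa$ be a relatively minimal elliptic surface with $\chi(\mathcal O_{X'})=d$ and Jacobian $J'$. Embed it in $\mathbb P^r\times B_\kappa$ by a complete linear system $|M|$. Then the residue field of its Hilbert point has transcendence degree at most*
$$\tau(J')+N(X')+u(J')+g+\dim\mathrm{PGL}_{r+1}$$
*over $k$.*

*Proof.* We may assume that $\kappa$ has infinite transcendence degree. Let $\kappa_1$ be an algebraically closed field of definition of $J'$, of transcendence degree $\tau(J')$.

*Step 1: the local classes.* Let $mF$ be a multiple fibre over $x$, and let $O=\kappa[[t]]$ be the completed local ring at $x$. Bertapelle and Tong construct an extension of perfect pro-algebraic groups
$$0\to\mathbb Z/m\to\operatorname{Pic}^0(X'_O)\to J'(O)\to0,\qquad 1\mapsto\mathcal O(F).$$
They prove two facts about it [BT, Introduction, §3 and §5]:

- Its class determines the local torsor among those of order $m$.
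- The kernel of restriction to $Y_i$ maps onto the kernel of $J'(O)\to J'(O/t^i)$.

By (4.1)(3), $\mathbb Z/m$ injects into $\operatorname{Pic}(Y)$. So the extension is pulled back from $G=J'(O/t^{N_x})$.

The group $G$ is defined over the algebraic closure of $\kappa_1(x)$. It is an extension of a semi-abelian variety by a connected unipotent group $H$. We have $\dim H=N_x-1$ unless $J'$ is additive at $x$. In that case $\dim H=N_x$, and $x$ is $\kappa_1$-rational.

The group $\operatorname{Ext}(G/H,\mathbb Z/m)$ is finite. The group $\operatorname{Ext}(H,\mathbb Z/m)$ embeds in the $\kappa$-points of the Serre dual of $H$, which has the same dimension as $H$ [Se]. Adjoin to $\kappa_1$ the point $x$ and the point of the Serre dual given by our extension. This raises the transcendence degree by at most $N_x$.

Doing so for all multiple fibres, we get an algebraically closed field $\kappa_0$ of transcendence degree at most $N(X')$ over $\kappa_1$. The collection of local classes of $X'$ has finite orbit under $\operatorname{Aut}(\kappa/\kappa_0)$.

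*Step 2: the global class.* Let $\alpha\in H^1(\kappa(B),J')$ be the class of $X'$. Let $\kappa_2\supset\kappa_0$ be an algebraically closed field of finite transcendence degree over which $\alpha$ and the embedding are defined.

Choose infinitely many conjugates of $\kappa_2$ which are algebraically independent over $\kappa_0$. Two of them give the same local classes. Hence there is a $\sigma\in\operatorname{Aut}(\kappa/\kappa_0)$ such that $\sigma\kappa_2$ is independent of $\kappa_2$ over $\kappa_0$ and
$$\alpha-\sigma\alpha\in\operatorname{Sha}(J'_\kappa).$$
By (2.4), $X'\to B_\kappa$ is defined over an algebraically closed extension $\kappa_3$ of $\sigma\kappa_2$ of transcendence degree at most $u(J')$.

*Step 3: the embedding.* The bundle $M$ is algebraically equivalent to a bundle $M_3$ defined over $\kappa_3$. Their difference restricts on the generic fibre to a point in the image of $\operatorname{Pic}^0(X')(\kappa)$, which is a divisible group. Translations are automorphisms of $X'$ over $B_\kappa$, and $M$ has positive degree on the fibres. So after a translation, $M$ and $M_3$ agree on the generic fibre.

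They then differ by a vertical divisor defined over $\kappa_3$ and an element of $\operatorname{Pic}^0(B)(\kappa)$. Adding a choice of basis, we see that the Hilbert point has transcendence degree at most $u(J')+g+\dim\mathrm{PGL}_{r+1}$ over $\sigma\kappa_2$. By independence, the same bound holds over $\kappa_0$. ∎

Let $M$ be a very ample line bundle on $X$ without higher cohomology. Let $R_M$ be the $R$-algebra pro-representing the extensions of $M$ to the versal family. The tangent and obstruction spaces of this problem are $H^1(\mathcal O_X)$ and $H^2(\mathcal O_X)$. Together with (4.3) this gives
$$\dim R_M\ge\dim R+1-d\ge2+h+10d+N.\tag{5.2}$$

**(5.3) Theorem.** *Let $R_M\to A$ be a finite local homomorphism to a domain of characteristic $p$. The induced family is projective. If $J'$ is the Jacobian of its geometric generic fibre, then*
$$\dim A\le h+N+g+\tau(J')+u(J').$$

*Proof.* Projectivity follows from Grothendieck's existence theorem. Let $z$ denote formal coordinates on $\mathrm{PGL}_{r+1}$, where $r+1=h^0(M)$. Varying a basis of the sections of the extension of $M$ defines a map from $\operatorname{Spec}R_M[[z]]$ to the Hilbert scheme of $\mathbb P^r\times\mathcal B$.

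A tangent vector to the closed fibre of this map gives a trivial deformation of $f$. It therefore maps to zero in the tangent space of the hull $R$, and it is determined by an infinitesimal automorphism of $X$ over $B$. So the closed fibre has dimension at most $h$. By finiteness, the same holds for the map from $\operatorname{Spec}A[[z]]$.

Thus $\dim A+\dim\mathrm{PGL}_{r+1}-h$ is at most the dimension of the closure of the image of $\operatorname{Spec}A[[z]]$. That dimension is the transcendence degree of the generic Hilbert point. Now apply (5.1) and (4.4). ∎

## 6. Formal liftings

In this section $p\ge5$. Theorem (5.3) concerns projective families, so we first measure how far a formal family is from being projective.

Suppose $d>0$. Let $\mathcal X$ be a formal deformation over a domain $A$, and form $\hat J$ and $\Phi$ from its Weierstrass datum. Fix an ample bundle $M$ on $X$, of degree $\nu$ on the fibres. Choose extensions $\mathcal M_U$ and $\mathcal M_b$ of $M$ to the pieces of (2.2).

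Over $A\{t\}$, the bundle $\mathcal M_U\otimes\mathcal M_b^{-1}$ has a class $\gamma_b\in\hat J(A\{t\})$. Let $\beta\in\Phi(A)$ be the class of $(\gamma_b)_b$. If $c\beta=0$ for some $c>0$, we can write
$$c\gamma_b=\gamma_U+\gamma'_b,\qquad \gamma_U\in\hat J(U_A),\quad\gamma_b'\in\hat J(A[[t]]).$$

**(6.1) Lemma.** *Suppose $c\beta=0$. Suppose also that, for each $b\in\Sigma$, a positive multiple of $\gamma'_b$ is the class of a line bundle on $\mathcal X_b$ of degree zero on every component of the closed fibre. Then some ample line bundle on $X$ extends to $\mathcal X$.*

*Proof.* Translating $\mathcal M_U$ by $\pm\gamma_U$ shows that $\nu\gamma_U$ is the class of a line bundle on $\mathcal X_U$. So for a suitable $c'>0$ we have bundles $\mathcal N_U$ and $\mathcal N_b$ with classes $c'\gamma_U$ and $c'\gamma_b'$, which have degree zero on all components of fibres.

The bundles $\mathcal M_U^{cc'}\otimes\mathcal N_U^{-1}$ and $\mathcal M_b^{cc'}\otimes\mathcal N_b$ are compatibly isomorphic over the local rings $A_j((t))$. By (2.2) they glue to a bundle on $\mathcal X$ which is ample on the fibres of $f$. Twist it by a sufficiently ample bundle from the base curve. ∎

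**(6.2) Proposition.** *Suppose $d>0$. Let $\mathcal X$ be a formal deformation over a $k$-domain $A$, with constant base curve and constant Weierstrass datum. Then there is a domain $A'$, finite over $A$, with*
$$\dim A'\ge\dim A-(d+g-1-u),$$
*over which some ample line bundle on $X$ extends.*

*Proof.* For large $e$, the point $p^e\beta$ lies in a smooth formal subgroup of $\Phi$ of dimension $d+g-1-u$. Its vanishing is therefore given by that many equations. Pass to a component of maximal dimension of their zero locus.

Let $A'$ be the normalization of this component in a finite extension $K$ of its function field. Choose $K$ so that, for each $b\in\Sigma$, all geometric components of the fibre of $\mathcal X_b$ at $t=0$ are defined over $K$. We verify the hypothesis of (6.1) over $A'$.

The scheme $\mathcal X_b$ is formally smooth over the complete normal ring $A'$ at its closed points. By the Ramanujam–Samuel theorem [EGA, 21.14.1], a Weil divisor on $\mathcal X_b$ is Cartier as soon as it is Cartier at the generic point of the reduction $X_b$ modulo $\mathfrak m_{A'}$.

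With $\delta$ as in (3.2), the section $\gamma'_b$ acts by translation over $A'[[t]][1/\delta]$. Translating $\mathcal M_b$ gives a line bundle of class $\nu\gamma_b'$ over this open set. The open set contains the generic point of $X_b$, so the bundle extends to a line bundle $\mathcal N$ on $\mathcal X_b$. It remains to correct its degrees.

Let $\rho$ be the number of components of the fibre of $X$ over $b$. The Jacobian is constant, so by (2.1) the fibre at $t=0$ over $K$ has at least $\rho$ components. Their closures $\mathcal D_i$ are Cartier divisors, and they are proper and flat over $A'$.

The restrictions of the $\mathcal D_i$ to $X_b$ are thus vertical divisors with the same intersection matrix, of rank at least $\rho-1$. So they span the vertical $\mathbb Q$-divisors modulo the fibre. As $\mathcal N$ has total degree zero, a positive power of $\mathcal N$, twisted by a combination of the $\mathcal D_i$, has degree zero on each component. This twist does not affect the class over $A'\{t\}$. ∎

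We now drop the assumption $d>0$.

**(6.3) Theorem.** *Let $p\ge5$, and let $(\mathcal B,\mathcal L,\tilde a_4,\tilde a_6)$ be a lifting of $(B,L,a_4,a_6)$ over $V$. After a finite extension of $V$, there is a formal lifting $\mathcal X\to\mathcal B$ of $f$ with this Weierstrass datum.*

*Proof.* Assume first that $d>0$ and $4d>2g-2$. Then $H^1(L^4)=H^1(L^6)=0$. So the deformations of $(L,a_4,a_6)$ on $\mathcal B$ are pro-represented by a power series ring over $V$ in
$$g+(4d+1-g)+(6d+1-g)-1=10d+1-g$$
variables. Choose the variables so that the given lifting is their common zero.

By (3.2), this ring maps to a component of $R$ of maximal dimension. Set the variables equal to zero, and again pass to a component of maximal dimension. We obtain a domain $A$ over which the versal family has the prescribed datum. By (4.3),
$$\dim A\ge1+h+N+(d+g-1).$$

Suppose that $p=0$ in $A$. Then the datum is constant. By (6.2) there is a domain $A'$, finite over $R$, with $\dim A'\ge1+h+N+u$, over which an ample bundle $M$ extends. Replace $M$ by a high power.

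Twisting the extension of $M$ by the universal deformation of $\mathcal O_B$ gives a homomorphism
$$R_M\to A'[[w_1,\dots,w_g]].$$
It is finite, because $A'$ is finite over $R$ and $H^1(\mathcal O_B)\to H^1(\mathcal O_X)$ is injective. The generic Jacobian is a base change of $J$, so it has $\tau=0$ and the same $u$. Now (5.3) gives
$$1+h+N+u+g\le h+N+g+u,$$
which is absurd.

So $A$ has characteristic zero. Choose a prime of coheight one not containing $p$, and normalize the quotient. This gives a local homomorphism from $A$ to a finite extension of $V$, as required.

In general we use a quadratic twist. Choose a line bundle $\mathcal P$ of large degree on $\mathcal B$, and a section $w$ of $\mathcal P^2$ whose reduction has simple zeros, none of them in $\Sigma$. Then
$$(\mathcal L\otimes\mathcal P,\ w^2\tilde a_4,\ w^3\tilde a_6)$$
lifts the minimal datum of a Jacobian $J'$ of large degree. At each $b\in\Sigma$, a square root of $w$ identifies it with the given datum over $V[[t]]$.

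By (2.3) there is a torsor under $J'$ with the same local classes as $X$ at the points of $\Sigma$. Apply the first part of the proof to its minimal model. After extending $V$, the pieces at these points give liftings $\mathcal X_b$ of $X_b$ with the prescribed datum.

Over $U$, the surface $X$ is a torsor under an elliptic scheme. Obstructions to lifting such a torsor lie in $H^2$ of the Lie algebra, and obstructions to lifting isomorphisms lie in $H^1$; see [Pa, §4]. These groups vanish over affine schemes. Hence $X_U$ lifts to a torsor $\mathcal X_U$ under the prescribed Jacobian, and $\mathcal X_U$ is isomorphic to $\mathcal X_b$ over $V\{t\}$ by an isomorphism lifting the given one. Glue the pieces by (2.2). ∎

**(6.4) Corollary.** *For $p\ge5$, every elliptic surface has a formal lifting over a finite extension of $W$. Elliptic surfaces without a formal lifting to characteristic zero exist if and only if $p\le3$.*

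*Proof.* Combine (3.1) and (6.3). For $p=2,3$ use the examples in [Pa]. ∎

## 7. Projective liftings

To apply (5.2) and (5.3) directly, we need to know that Jacobians with large $u$ are rare. It was shown in [LLSTT] that $u=0$ on a dense open set of Jacobians of large degree. We need an estimate for every value of $u$.

**(7.1) Lemma.** *Suppose that $g=0$, or that $p\ge3$ and $d\ge2g-1$. Then every Jacobian $J'$ of degree $d$ over $B_\kappa$ satisfies*
$$\tau(J')+u(J')\le10d+1-g.$$

*Proof.* For $d=g=0$ this is clear, so let $d>0$. The line bundle $L$ of $J'$ is defined over an algebraically closed field $\kappa_1$ of transcendence degree at most $g$. We work over $\kappa_1$.

Since $H^1(L^i)=0$ for $i\ge1$, the minimal Weierstrass model has a global equation in the affine space
$$\mathbb A=\bigoplus_{i\in\{1,2,3,4,6\}}H^0(L^i).$$
The coordinate changes form a connected group $G$. Its stabilizers at equations with non-zero discriminant are finite, and $\dim\mathbb A-\dim G=10d+1-2g$.

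Let $Z\subset\mathbb A$ be the closure over $\kappa_1$ of the orbit of an equation for $J'$, and let $c$ be its codimension. Then $J'$ is defined over an extension of $\kappa_1$ of transcendence degree $\dim Z-\dim G$. Hence
$$\tau(J')\le10d+1-g-c.$$
It remains to prove $u(J')\le c$. We may assume $c<d+g-1$.

We will find a linear subspace $E\subset\mathbb A$ of dimension $c+1$ such that $u\le c$ on $E\setminus\{0\}$. This suffices. Indeed, $Z$ is stable under weighted scaling and so contains $0$. Therefore $Z\cap E$ has positive dimension, and semicontinuity of $u$ applies.

*Case $g=0$.* Consider the equations $y^2+wxy=x^3$ with $0\ne w\in H^0(L)$. Here $\hat J$ is the kernel of the restriction of $\hat{\mathbb G}_m$ to $\operatorname{div}w$. So $\Phi$ is the formal group of the generalized Jacobian with modulus $\operatorname{div}w$, and
$$u=\sum_{w(b)=0}(\operatorname{ord}_bw-1).$$
The locus $u\ge i$ has codimension at least $i$ in $\mathbb P(H^0(L))=\mathbb P^d$. A general subspace $E\subset H^0(L)$ of dimension $c+1$ has the required property.

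*Case $p\ge3$.* Consider the equations $y^2=x^3+sx^2$ with $0\ne s\in H^0(L^2)$. Now $\Phi$ is the anti-invariant part of the formal Picard group of the double cover $z^2=s$ of $B$. The unipotent part of that Picard group comes from the singular points, so
$$u\le\sum_{s(b)=0}\Big\lfloor\frac{\operatorname{ord}_bs-1}2\Big\rfloor.$$
The linear system $|L^2|$ has dimension $2d-g\ge c$. We claim that the locus where this sum is at least $i$ has dimension at most $2d-g-i$.

On this locus $\operatorname{div}s$ has at most $2d-2i$ distinct points, which proves the claim for $i\ge g$.

If $i<g$, then $\operatorname{div}s$ contains a divisor $D$ of degree $2i+r$ supported on $r\le i$ points. Such divisors depend on $r$ parameters. By Riemann–Roch and Clifford's theorem, the locus has dimension at most
$$\max\{2d-2i-g,\ d-i+r/2\}.$$
This is at most $2d-g-i$, because $r\le g-1\le d-g$. So a general subspace $E\subset H^0(L^2)$ of dimension $c+1$ works. ∎

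**(7.2) Theorem.** *Suppose that $g=0$, or that $p\ge3$ and $d\ge2g-1$. For every lifting $\mathcal B$ of $B$ over $V$, there is a projective lifting $\mathcal X\to\mathcal B$ of $f$ over a finite extension of $V$.*

*Proof.* Let $A$ be a component of $R_M$ of maximal dimension. If $p=0$ in $A$, then (5.3) and (7.1) give $\dim A\le1+h+10d+N$, contrary to (5.2). So $A$ has characteristic zero and maps to a finite extension of $V$. The resulting formal lifting carries an ample line bundle, and is therefore projective. ∎

**(7.3) Theorem.** *Let $p\ge5$ and $d>0$. Suppose that $u(J)=0$, or that $f$ has a multisection of degree prime to $p$. Then the lifting in (6.3) can be chosen projective.*

*Proof.* Start with a formal lifting from (6.3), and use the notation preceding (6.1). In the second case, choose $M$ with $\nu$ prime to $p$. In both cases multiplication by $\nu$ on the formal group $\Phi$ over $V$ is finite and flat. After extending $V$, we may write $\beta=\nu\alpha$.

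Represent $\alpha$ by elements $\alpha_b\in\hat J(V\{t\})$. Change the gluing isomorphisms of (2.2) by the translations $\pm\alpha_b$, with the sign that replaces $\gamma_b$ by $\gamma_b-\nu\alpha_b$. The new lifting has the same Weierstrass datum, and it has $\beta=0$.

Multiple fibres in characteristic zero are cohomologically flat [Ra]. So $H^1(\mathcal X_b,\mathcal O)[1/p]$ is an invertible module over $V[[t]][1/p]$. It thus equals its determinant, which is the Lie algebra of the lifted Jacobian with $p$ inverted.

The points $p^e\gamma'_b$ tend to zero $p$-adically. For large $e$ we can therefore write $p^e\gamma'_b=\exp(p\eta)$ with $\eta\in H^1(\mathcal X_b,\mathcal O)$. The class
$$\exp(p\eta)\in H^1(\mathcal X_b,1+p\mathcal O)$$
gives a line bundle which represents $p^e\gamma'_b$ and is trivial on $X_b$. Now (6.1) and Grothendieck's existence theorem finish the proof. ∎
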